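\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\hm}{\mathcal{H}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\lip}{\operatorname{lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title{Lipschitz surfaces of least area in metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a complete metric space with a quadratic isoperimetric inequality for curves is Lipschitz $1$--connected: every $L$--Lipschitz loop extends to a $KL$--Lipschitz disc, where $K$ depends only on the isoperimetric constant. We also prove that the problems of Plateau and Plateau--Douglas have Lipschitz solutions in proper metric spaces with a local quadratic isoperimetric inequality. These results improve the known H\"older theorems. Both come from one construction in the plane, which further shows that a Sobolev surface of class $W^{1,q}$, $q>2$, with Lipschitz boundary becomes Lipschitz after a monotone change of parameters.
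\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Introduction}
Plateau's problem asks for a disc of least area with a given boundary curve. The Plateau--Douglas problem asks the same for surfaces of prescribed genus with several boundary curves. In proper metric spaces the first problem was solved by Lytchak--Wenger \cite{LW17}. The second was solved by Fitzi--Wenger \cite{FW21} for spaces with a local quadratic isoperimetric inequality. Creutz \cite{Cre22} and Creutz--Fitzi \cite{CF23} treated singular curves, and the latter paper removes the isoperimetric hypothesis from the existence theorem. See also \cite{LS26} for recent work on least-area discs.

The solutions of \cite{LW17}, \cite{FW21} and \cite{CF23} are Sobolev maps. In the presence of a local quadratic isoperimetric inequality they can be chosen H\"older continuous, and under an upper curvature bound they are locally Lipschitz away from the boundary curves. In general the conformal parametrization in which they are found is no better than H\"older, as a Euclidean cone of total angle less than $2\pi$ shows. This leaves open whether the least area is attained by any Lipschitz map.

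Behind this lies a more basic question. A metric space is called \emph{Lipschitz $1$--connected} if, for some $K$, every $L$--Lipschitz map from the circle extends to a $KL$--Lipschitz map from the disc. This property is the standard hypothesis in extension and filling theorems, see \cite{LS05} and \cite{You14}, and it implies a quadratic isoperimetric inequality. Does the converse hold? Papasoglu \cite{Pap96} proved that the asymptotic cones of a group with quadratic Dehn function are simply connected. Lytchak--Wenger--Young \cite{LWY20} obtained $\alpha$--H\"older extensions, for every $\alpha<1$, in such cones and in locally compact geodesic spaces with a quadratic isoperimetric inequality. They left open the case $\alpha=1$, and to our knowledge theirs is the best previous result in this generality.

In this paper we answer both questions affirmatively.

\subsection{Statement of results}
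We write $D$ for the open unit disc, $\ell(c)$ for the length of a curve, and $\Area(u)$ for the parametrized Hausdorff area of a Sobolev map. Section~\ref{sec:prelim} contains the background. As in \cite{FW21}, the isoperimetric inequality is required only for Sobolev discs, which need not even be continuous.

\begin{defn}
Let $C_0>0$ and $0<l_0\leq\infty$. A complete metric space $X$ has a $(C_0,l_0)$--quadratic isoperimetric inequality if each Lipschitz loop $c\colon S^1\to X$ with $\ell(c)\leq l_0$ is the trace of some $u\in W^{1,2}(D,X)$ with $\Area(u)\leq C_0\,\ell(c)^2$.
\end{defn}

We speak of a \emph{local} quadratic isoperimetric inequality if this holds for some $C_0$ and $l_0$, and we drop the word local if $l_0=\infty$.

\begin{thm}\label{thm:connected}
For every $C_0$ there exists $K$ with the following property. If a complete metric space $X$ has a $(C_0,l_0)$--quadratic isoperimetric inequality, then every $L$--Lipschitz map $S^1\to X$ with $8L\leq l_0$ has a $KL$--Lipschitz extension to $\overline D$.
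\end{thm}

No compactness or finite dimensionality of $X$ is needed here.

To state the second result, let $\Gamma\subset X$ be a disjoint union of $k\geq 1$ rectifiable Jordan curves. Let $\mathcal M(k,p)$ consist of the compact orientable surfaces with $k$ boundary circles, total genus at most $p$ and no closed component. For such a surface $M$, let $\Lambda(M,\Gamma,X)$ be the set of maps in $W^{1,2}(M,X)$ whose trace is a weakly monotone parametrization of $\Gamma$, and let $a(M,\Gamma,X)$ be the infimum of their areas. A connected surface $M$ of genus $p$ satisfies the \emph{Douglas condition} if $a(M,\Gamma,X)$ is finite and
$$a(M,\Gamma,X)<a(M^*,\Gamma,X)$$
whenever $M^*\in\mathcal M(k,p)$ is connected of smaller genus, or has two components and total genus $p$.

\begin{thm}\label{thm:PD}
Let $X$ be a proper metric space with a local quadratic isoperimetric inequality, let $\Gamma\subset X$ be as above, and let $p\geq 0$.
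\begin{enumerate}
\item[(i)] If the connected surface $M\in\mathcal M(k,p)$ of genus $p$ satisfies the Douglas condition, then there is a Lipschitz map $u\in\Lambda(M,\Gamma,X)$ with $\Area(u)=a(M,\Gamma,X)$.
\item[(ii)] If the minimum of $a(M,\Gamma,X)$ over $M\in\mathcal M(k,p)$ is finite, then it is the area of a Lipschitz map $u\in\Lambda(M,\Gamma,X)$ for some $M\in\mathcal M(k,p)$.
\end{enumerate}
\end{thm}

The map $u$ is Lipschitz on all of $M$, including the boundary. The case $k=1$, $p=0$ gives Lipschitz solutions of Plateau's problem. In view of the cone mentioned above, $u$ cannot be required to be conformal as well.

Theorem~\ref{thm:PD} follows from a statement about arbitrary Sobolev surfaces, which is a two-dimensional counterpart of parametrizing a curve by arc length. A continuous surjection is called \emph{monotone} if its fibers are connected.

\begin{thm}\label{thm:reparam}
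Let $M$ be a smooth compact surface, $X$ a complete metric space and $q>2$. Let $u\in W^{1,q}(M,X)$ be continuous and suppose that $u|_{\partial M}$ is Lipschitz. Then there is a monotone Lipschitz map $\Psi\colon M\to M$, equal to the identity on $\partial M$, such that $u\circ\Psi$ is Lipschitz and
$$\Area(u\circ\Psi)=\Area(u).$$
\end{thm}

The theorem fails for $q=2$, see Section~\ref{sec:extensions}. Our map $\Psi$ collapses some arcs, and we do not know whether it can be chosen to be a homeomorphism.

Finally, we record two consequences of Theorem~\ref{thm:connected}.

\begin{cor}\label{cor:equiv}
For a complete length space $X$ the following are equivalent:
\begin{enumerate}
\item[(i)] $X$ has a quadratic isoperimetric inequality.
\item[(ii)] $X$ is Lipschitz $1$--connected.
\item[(iii)] There exists $K$ such that every $L$--Lipschitz map from a subset of $\R^2$ to $X$ has a $KL$--Lipschitz extension to $\R^2$.
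\end{enumerate}
\end{cor}

\begin{cor}\label{cor:groups}
Let $G$ be a finitely presented group whose Dehn function is at most quadratic. Then every asymptotic cone of $G$ is Lipschitz $1$--connected, and so is the universal cover of every closed Riemannian manifold with fundamental group $G$.
\end{cor}

This applies, for instance, to $\operatorname{SL}_n(\Z)$ for $n\geq 5$ by \cite{You13} and to Thompson's group $F$ by \cite{Gub06}.

\subsection{Elements of proof}
Consider a Sobolev map on the unit square. By a variant of Lipschitz truncation it can be made $\lambda$--Lipschitz outside a family of small squares, which we call holes, and $\lambda$ can be chosen so that the holes have total area much less than $\lambda^{-2}$. One would like to repeat the procedure in each hole. Iterated fillings of this kind go back to \cite{Pap96} and \cite{LWY20}. The difficulty is that each repetition multiplies the Lipschitz constant by a fixed factor, so that the limit is only H\"older.

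We avoid this loss by magnifying every hole by the factor $\lambda$ before repeating. The complement of the holes may be compressed by a large bounded factor, since it is never modified again. There is enough area for the magnified holes. However, they may touch each other and have infinitely many different sizes, and the compression must be bounded independently of their arrangement.

Proposition~\ref{prop:doubling} achieves this, and it is the main new ingredient. We first surround the holes by larger squares in which they are very sparse. Optimal transport gives a $1$--Lipschitz map of the plane under which the preimage of each larger square contains a long tube. Because the holes are sparse, the square can be cut into tiles without cutting any hole, and the magnified tiles can be lined up inside the tube. Maps that stretch a planar set of small measure were constructed earlier by Alberti--Cs\"ornyei--Preiss \cite{ACP05} and Fischer--Kneuss \cite{FK19}. They increase area on the set, whereas we need to increase lengths in all directions.

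\section{Preliminaries}\label{sec:prelim}

\subsection{Basic notation}
Squares are closed and have sides parallel to the axes, and $Q=[0,1]^2$. We write $s(R)$ for the side length of a square $R$ and $tR$ for the concentric square of side $t\,s(R)$. A \emph{homothety} is a map $z\mapsto az+b$ with ratio $a>0$. Lebesgue measure is denoted by $|\cdot|$.

A \emph{family} of squares is always countable, with pairwise disjoint interiors. For a family $\cR$ in $Q$ we let $|\cR|$ be its total area, and we let $Q\setminus\cR$ be the complement in $Q$ of the interiors of its members. This compact set contains $\partial Q$ and the boundary of each $R\in\cR$.

\begin{lem}\label{lem:glue}
Let $Q\setminus\cR\subset A\subset Q$. If a map $w\colon A\to X$ is $K$--Lipschitz on $Q\setminus\cR$ and on $A\cap R$ for each $R\in\cR$, then it is $K$--Lipschitz.
\end{lem}

\begin{proof}
Let $x,y\in A$ be points that do not lie in a common square of $\cR$. Cut the segment $[x,y]$ where it leaves the square whose interior contains $x$ and where it enters the square whose interior contains $y$, if there are such squares. Now apply the triangle inequality.
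\end{proof}

Under a monotone map between compact metric spaces, preimages of closed connected sets are connected. Hence compositions of monotone maps are monotone. If monotone maps $\Psi_j\colon Q\to Q$ converge uniformly to $\Psi$, then $\Psi$ is monotone too. Indeed, each of its fibers is a decreasing intersection of continua of the form $\Psi_j^{-1}(B_j)$, where $B_j$ is a closed disc intersected with $Q$.

A \emph{reparametrization} of a square or of a compact surface is a monotone Lipschitz self-map that is the identity on the boundary. Suppose that each square of a family $\cR$ is given a $K$--Lipschitz reparametrization. Together with the identity on $Q\setminus\cR$, these maps form a $K$--Lipschitz reparametrization of $Q$.

For $0<t<1$, let $\kappa_{R,t}$ be the map that sends $tR$ onto $R$ by a homothety and projects the rest of $R$ radially onto $\partial R$. It is a reparametrization of $R$ whose Lipschitz constant depends only on $t$.

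\subsection{Sobolev maps and upper gradients}
Let $(X,d)$ be a complete metric space. For the spaces $W^{1,q}(M,X)$, traces, the Reshetnyak energy $E_+^q$ and the parametrized area we follow \cite[Section 2]{FW21}. Sobolev maps with matching traces can be glued \cite[Theorem 1.12.3]{KS93}.

A Borel function $g$ with values in $[0,\infty]$ is an \emph{upper gradient} of a map $u$ if $d(u(x),u(y))\leq\int_\gamma g$ for every rectifiable curve $\gamma$ from $x$ to $y$. Every $u\in W^{1,q}(M,X)$ has a representative with an upper gradient $g$ for which $\|g\|_{L^q}^q$ is as close to $E_+^q(u)$ as we wish, see \cite[Chapter 7]{HKST15}. If the trace is Lipschitz, the representative can be chosen to agree with it at every boundary point. For $q>2$ it is the continuous representative.

We use two simple rules. First, if $\Phi$ is Lipschitz, with pointwise Lipschitz constant
$$\lip\Phi(z)=\limsup_{z'\to z}\frac{|\Phi(z')-\Phi(z)|}{|z'-z|},$$
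then $(g\circ\Phi)\lip\Phi$ is an upper gradient of $u\circ\Phi$. Second, if $u$ is $L$--Lipschitz on $\partial M$, then the function equal to $L$ on $\partial M$ and to $L+g$ elsewhere is again an upper gradient. To see this, cut a curve at its first and last points on $\partial M$.

For a Borel function $f\geq0$ on the plane, polar coordinates give
\begin{equation}\label{eq:polar}
\int_{B(x,r)}\Big(\int_{[x,m]}f\Big)\,dm\leq r^2\int_{B(x,r)}\frac{f(z)}{|z-x|}\,dz.
\end{equation}
Let $g$ be an upper gradient of $u\colon Q\to X$, extended by zero. Given $x,y\in Q$, average over the paths $[x,m]\cup[m,y]$, where $m\in Q$ ranges over the disc with diameter $[x,y]$. By \eqref{eq:polar} we obtain
\begin{equation}\label{eq:riesz}
d(u(x),u(y))\leq C\int_{B(x,2|x-y|)}g(z)\Big(\frac1{|z-x|}+\frac1{|z-y|}\Big)dz
\end{equation}
with an absolute constant $C$. In particular, $u$ is continuous if $g\in L^q$ for some $q>2$.

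\begin{lem}\label{lem:area}
Let $u\in W^{1,q}(M,X)$ be continuous, where $q>2$. If $\Psi$ is a reparametrization of $M$ such that $u\circ\Psi$ is Lipschitz, then $\Area(u\circ\Psi)=\Area(u)$.
\end{lem}

\begin{proof}
Both $u$ and $u\circ\Psi$ send null sets to $\hm^2$--null sets. By the area formula, the area of each is therefore the integral of its multiplicity function, see \cite{LW17} and \cite[Section 2]{FW21}. Almost every fiber of the Lipschitz map $\Psi$ is finite and hence, being connected, is a single point. So the two multiplicity functions agree $\hm^2$--almost everywhere.
\end{proof}

\section{Magnifying a sparse family of squares}

This section concerns only the plane. Its aim is the following result.

\begin{prop}\label{prop:doubling}
There are constants $0<\delta<1/16$ and $K_0$ with the following property. Let $\cR$ be a family of dyadic squares in $Q$ with $|\cR|\leq\delta$. Then there exist a $K_0$--Lipschitz reparametrization $\Psi$ of $Q$ and a family $\{R':R\in\cR\}$ of dyadic squares in $Q$ such that $\Psi$ maps each $R'$ onto $R$ by a homothety of ratio $1/2$.
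\end{prop}

A map $P\colon\R^2\to\R^2$ is \emph{firmly nonexpansive} if $T=2P-\id$ is $1$--Lipschitz. Such maps are $1$--Lipschitz, and they form a convex set that contains the identity. Their fibers are convex, since $P^{-1}(x)$ is the fixed point set of the $1$--Lipschitz map $z\mapsto 2x-T(z)$. We denote the center of a square $S$ by $c_S$.

\begin{lem}\label{lem:transport}
Let $\cS$ be a family of squares in $Q$ with $|\cS|\leq10^{-7}$. Then there is a firmly nonexpansive map $P$ such that $|P(z)-z|\leq1/4$ for all $z$ and such that, for each $S\in\cS$, the fiber $P^{-1}(c_S)$ contains a segment $I_S$ of length $10^3s(S)$.
\end{lem}

\begin{proof}
We may assume that $\cS$ is not empty. Let $B$ be the open disc centered at the origin with area $10^6|\cS|$. Its radius is less than $1/4$. By Brenier's theorem \cite{Bre91}, there is a convex function $\varphi$ on $B$ whose gradient pushes Lebesgue measure on $B$ forward to the measure with an atom of mass $10^6|S|$ at each $c_S$. Put
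$$\psi(x)=\sup_{y\in B}\big(x\cdot y-\varphi(y)\big).$$
This is a finite convex function whose subdifferentials $\partial\psi(x)$ lie in $\overline B$. If $y\in B$ and $\nabla\varphi(y)=c_S$, then $y$ attains the supremum for $x=c_S$, and so $y\in\partial\psi(c_S)$. The compact convex set $\partial\psi(c_S)$ thus has area at least $10^6|S|$, and hence diameter at least $10^3s(S)$.

By \cite{Mor65}, the proximal map $P=(\id+\partial\psi)^{-1}$ is defined and single-valued on all of $\R^2$, and it is firmly nonexpansive. Its fibers are $P^{-1}(x)=x+\partial\psi(x)$, which gives both assertions.
\end{proof}

Let $Q^+=4Q=[-3/2,5/2]^2$. In the situation of Lemma~\ref{lem:transport}, choose an endpoint $z_S$ of $I_S$, and let $B_S$ be the square with center $z_S$ and side $s(S)/4$. The map $P$ may be very degenerate on $B_S$. The next lemma replaces it by a homothety there, for all $S$ at once.

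\begin{lem}\label{lem:insert}
There is a $2$--Lipschitz reparametrization $F$ of $Q^+$ that maps $B_S$ onto $\frac18S$ by a homothety for every $S\in\cS$.
\end{lem}

\begin{proof}
Let $T=2P-\id$, and let $\Pi_r$ be the nearest point projection onto $[-r,r]^2$. The map $\id-\Pi_r$ is $1$--Lipschitz, and $|\Pi_r(z)-\Pi_{r'}(z)|\leq\sqrt2\,|r-r'|$. For each $x\in\R^2$ we define a firmly nonexpansive map $P_x$. If $x\in S$ for some $S\in\cS$, we set
$$P_x(z)=\tfrac12\Big(z+T\big(z-\Pi_{r(x)}(z-z_S)\big)\Big),\qquad r(x)=\tfrac12\dist(x,\partial S).$$
For all other $x$ we set
$$P_x(z)=z+t(x)\big(P(z)-z\big),\qquad t(x)=\max\{0,1-\dist(x,Q)\}.$$
Note that $P_x=P$ for every $x\in Q\setminus\cS$.

Fix $z$. The map $x\mapsto P_x(z)$ is $\frac12$--Lipschitz on each $S$, constant on $Q\setminus\cS$, and $\frac14$--Lipschitz outside the interior of $Q$. By the argument of Lemma~\ref{lem:glue} it is $\frac12$--Lipschitz on the plane, so it has a unique fixed point $F(z)$. The inequality
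$$|F(z)-F(z')|\leq|z-z'|+\tfrac12|F(z)-F(z')|$$
shows that $F$ is $2$--Lipschitz. Each fiber $F^{-1}(x)=P_x^{-1}(x)$ is convex, and it equals $\{x\}$ if $\dist(x,Q)\geq1$. Thus $F$ maps $Q^+$ to itself and is the identity on $\partial Q^+$ and outside $Q^+$. It is therefore surjective and restricts to a reparametrization of $Q^+$.

Finally, let $z\in B_S$ and $x=c_S+(z-z_S)/2$. Then $x\in\frac18S$, so $r(x)\geq s(S)/8$ and $\Pi_{r(x)}(z-z_S)=z-z_S$. Since $T(z_S)=2c_S-z_S$, we obtain $P_x(z)=x$. Hence $F(z)=c_S+(z-z_S)/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:doubling}]
Set $N=2^8$, $\eta=(2N)^{-2}$ and $\delta=10^{-7}\eta$. Let $E$ be the union of the squares of $\cR$, and let $\cS$ be the family of maximal dyadic squares $S\subset Q$ with $|S\cap E|>\eta|S|$. Then $|\cS|\leq10^{-7}$, and each square of $\cR$ lies in a square of $\cS$. Since $Q\notin\cS$, maximality gives
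$$|S\cap E|\leq4\eta|S|=N^{-2}|S|.$$
Cut each $S\in\cS$ into $N^2$ congruent squares, which we call tiles. The tiles are dyadic, and by the last inequality each square of $\cR$ lies in a tile. It therefore suffices to prove the conclusion for the family of all tiles.

Apply Lemmas~\ref{lem:transport} and \ref{lem:insert} to $\cS$. Let $U_S$ be the open neighborhood of $I_S$ of radius $s(S)/2$. It is convex and contains $B_S$. The $1$--Lipschitz map $P$ sends $U_S$ into the interior of $S$, so the sets $U_S$ are pairwise disjoint. They lie in $Q^+$ because $P$ moves points by at most $1/4$.

Let $\kappa$ be the reparametrization of $Q^+$ that equals $\kappa_{S,1/8}$ on each $S\in\cS$ and the identity elsewhere. Then $\kappa\circ F$ maps $B_S$ onto $S$ by a homothety. Cut each $B_S$ into $N^2$ congruent squares $Y$. Let $\kappa'$ equal $\kappa_{Y,1/2}$ on each of these and the identity elsewhere. The squares $\frac12Y$ are pairwise disjoint, and $\kappa\circ F\circ\kappa'$ maps them onto the tiles by homotheties. We call them the small squares.

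We next find $N^2$ large squares in $U_S$. Write $s=s(S)$. Take $10^3$ squares of side $0.7s$ whose centers lie on $I_S$ and are spaced $s$ apart. Each contains $100$ dyadic squares of side $s/16$, and from each of these we keep the lower left quarter. This gives $10^5\geq N^2$ dyadic squares of side $s/32=8s/N$. They have distance at least $s/200$ from each other and from the complement of $U_S$. We keep $N^2$ of them.

There is a diffeomorphism $\Theta_S$ with compact support in $U_S$ that maps the large squares onto the small squares by homotheties. To construct it, shrink the large squares towards their centers, move them one at a time along arcs in $U_S$, and expand them to the required size. The Lipschitz constant of $\Theta_S$ can be bounded by an absolute constant. Indeed, normalize so that $s=1$ and $z_S=0$. Then the small squares are fixed, while the direction of $I_S$ and the positions of the large squares range over a compact set. A diffeomorphism that serves one configuration serves all nearby ones after it is precomposed with cut-off translations of the large squares. So the bound is locally uniform, and hence uniform.

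Let $\Theta$ equal $\Theta_S$ on each $U_S$ and the identity elsewhere. This is a homeomorphism of $Q^+$, and its Lipschitz constant is bounded by the argument of Lemma~\ref{lem:glue}. Let $\pi\colon Q^+\to Q$ be the radial retraction. The map
$$\pi\circ\kappa\circ F\circ\kappa'\circ\Theta\colon Q^+\to Q$$
is monotone and has an absolute Lipschitz bound. It maps the large squares onto the tiles by homotheties of ratio $1/8$. On $\partial Q^+$ it agrees with the homothety of ratio $1/4$ from $Q^+$ onto $Q$. Identify $Q^+$ with $Q$ by this homothety, under which the large squares remain dyadic. We obtain the required map $\Psi$.
\end{proof}

From now on, $\delta$ denotes the constant of Proposition~\ref{prop:doubling}.

\begin{cor}\label{cor:magnify}
Let $A\geq1$, and let $\cR$ be a family of dyadic squares in $Q$ with $A^2|\cR|\leq\delta$. Then there exist a reparametrization $\Psi$ of $Q$ and a family $\cR'=\{R':R\in\cR\}$ of squares of side at most $1/2$ such that
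\begin{enumerate}
\item[(i)] $\Psi$ maps each $R'$ onto $R$ by a homothety of ratio at most $1/A$;
\item[(ii)] $\Psi(Q\setminus\cR')\subset Q\setminus\cR$;
\item[(iii)] the Lipschitz constant of $\Psi$ is bounded by a non-decreasing function of $A$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $m\geq 0$ be the least integer with $2^m\geq A$, and apply Proposition~\ref{prop:doubling} $m$ times. This is possible because $4^{m-1}|\cR|\leq\delta$. We obtain (i) and (iii), and $|\cR'|\leq4\delta<1/4$. By (i), the fiber of $\Psi$ over an interior point of $R$ has an isolated point in the interior of $R'$. Being connected, it contains no other point. This proves (ii).
\end{proof}

\section{Lipschitz maps with holes}

In this section $q\geq1$, and $C$ denotes constants that depend only on $q$. We call $\big(\frac1{|R|}\int_Rg^q\big)^{1/q}$ the \emph{$q$--mean} of $g$ over a square $R$, and we use the same term for segments.

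Lipschitz truncation normally changes a map on the set where its gradient is large, see for example \cite{HKST15}. We need a version that only changes the parametrization. The first step makes a map Lipschitz on the boundary of a square.

\begin{lem}\label{lem:collar}
Let the sides of a square $R$ be divided into segments, called edges, of length at least $s(R)/4$. Let $v\colon R\to X$ have an upper gradient $g$ whose $q$--means over $R$ and over every edge are at most $\lambda$, where $\lambda>0$. Then there is a monotone $C$--Lipschitz map $\tau\colon R\to R$ with the following properties:
\begin{enumerate}
\item[(i)] $\tau$ maps each edge $e$ homeomorphically onto itself and fixes its endpoints. The map $\tau|_e$ depends only on $\lambda$ and $g|_e$, and it is the identity if $g|_e$ is constant.
\item[(ii)] $v\circ\tau$ is $C\lambda$--Lipschitz on $\partial R$ and has an upper gradient whose $q$--mean over $R$ is at most $C\lambda$.
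\end{enumerate}
\end{lem}

\begin{proof}
By scaling we may assume that $s(R)=1$. Identify each edge $e$ with an interval. Let $\sigma\colon e\to e$ be the increasing, absolutely continuous homeomorphism whose derivative is a constant multiple of $\lambda+g$. The average of $\lambda+g$ over $e$ is at most $2\lambda$. Hence $\sigma'\geq1/2$ and $g\leq2\lambda\sigma'$ almost everywhere, and $v\circ\sigma^{-1}$ is $2\lambda$--Lipschitz on $e$. For $t\in[0,1]$ put $\sigma_t=(1-t)\id+t\sigma$ on each edge.

On $\frac12R$ let $\tau$ be the homothety onto $R$. On the remaining annulus use the biLipschitz coordinates
$$(x,t)\in\partial R\times[0,1]\longmapsto c_R+\tfrac{1+t}2(x-c_R),$$
and set $\tau(x,t)=\sigma_t^{-1}(x)$. The two definitions agree for $t=0$. Since $\sigma_t'\geq1/2$, the map $\tau$ is $C$--Lipschitz. Its fibers are points and arcs of the form $\{(\sigma_t(y),t):0\leq t\leq1\}$. On $\partial R$ we have $\tau=\sigma^{-1}$, which gives (i) and the first part of (ii).

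It remains to estimate the upper gradient $(g\circ\tau)\lip\tau$ on the annulus. If $\sigma$ is differentiable at $y=\tau(x,t)$, then the equation $x=\sigma_t(y)$ gives $\lip\tau(x,t)\leq C/\sigma_t'(y)$. This applies to almost every $(x,t)$, because each $\sigma_t$ is absolutely continuous. Substituting $x=\sigma_t(y)$, we find
$$\int_0^1\!\!\int_{\partial R}\big((g\circ\tau)\lip\tau\big)^q\,dx\,dt\leq C\int_0^1\!\!\int_{\partial R}g^q\,(\sigma_t')^{1-q}\,dy\,dt\leq C\lambda^q.\qedhere$$
\end{proof}

\begin{prop}\label{prop:holes}
There exists $C_1\geq1$, depending only on $q$, with the following property. Let $u\colon Q\to X$ have an upper gradient $g\in L^q(Q)$ and be $L$--Lipschitz on $\partial Q$. Let $\lambda>0$ satisfy $\lambda\geq C_1(\|g\|_{L^q}+L)$. Then there exist a $C_1$--Lipschitz reparametrization $\Phi$ of $Q$ and a family $\cR$ of dyadic squares in $Q$ such that
\begin{enumerate}
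\item[(i)] $u\circ\Phi$ is $C_1\lambda$--Lipschitz on $Q\setminus\cR$;
\item[(ii)] on each $R\in\cR$, the map $u\circ\Phi$ has an upper gradient with $q$--mean at most $C_1\lambda$;
\item[(iii)] $\displaystyle|\cR|\leq C_1\lambda^{-q}\int_{\{g>\lambda/C_1\}}g^q$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\kappa=\kappa_{Q,1/2}$ and $u_0=u\circ\kappa$. By the rules in Section~\ref{sec:prelim}, the map $u_0$ has an upper gradient $g_0$ that equals $2L+2g\circ\kappa$ in the interior of $\frac12Q$ and is at most $CL$ elsewhere. Extend $g_0$ by zero. Let $\Omega$ be the set of points of $Q$ that lie in an open disc on which the average of $g_0^q$ exceeds $\lambda^q$.

A disc that meets $\partial Q$ either misses $\frac12Q$ or has radius at least $1/8$. So, if $C_1$ is large, $\Omega$ misses $\partial Q$ and is open in the plane. The weak type inequality for the maximal function gives
$$|\Omega|\leq C\lambda^{-q}\int_{\{g_0^q>\lambda^q/2\}}g_0^q\leq C\lambda^{-q}\int_{\{g>\lambda/8\}}g^q.$$
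Let $G=Q\setminus\Omega$. For $x\in G$ and $r>0$, summing over dyadic annuli yields
\begin{equation}\label{eq:good-points}
\int_{B(x,r)}\frac{g_0(z)}{|z-x|}\,dz\leq C\lambda r.
\end{equation}
By \eqref{eq:riesz}, the map $u_0$ is $C\lambda$--Lipschitz on $G$.

Let $\cR$ be the Whitney decomposition of $\Omega$ into dyadic squares \cite[Chapter VI]{Ste70}. Then (iii) holds. We have $\diam R\leq\dist(R,G)\leq4\diam R$, and the side lengths of touching squares differ by a factor of at most $4$. We call the corners of these squares vertices. They divide the boundaries of the squares into edges. For a vertex $a$, let $s_a$ be the least side length of a square containing $a$, and let $B_a=B(a,100s_a)$. This disc meets $G$, so
\begin{equation}\label{eq:whitney}
\int_{B_a}g_0^q\leq C\lambda^qs_a^2.
\end{equation}

We now move the edges into good position. Let $\varepsilon>0$ be a small absolute constant. By \eqref{eq:whitney} and Fubini's theorem, for each vertex $a$ we can choose $a'\in B(a,\varepsilon s_a)$ with
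\begin{equation}\label{eq:vertex}
\int_{B_a}\frac{g_0^q(z)}{|z-a'|}\,dz\leq C\lambda^qs_a.
\end{equation}
Let $e=[a,b]$ be an edge with midpoint $m$ and length $\ell(e)$. By \eqref{eq:polar} and \eqref{eq:vertex}, we can choose $m'\in B(m,\varepsilon\ell(e))$ with
$$\int_{[a',m']}g_0^q+\int_{[m',b']}g_0^q\leq C\lambda^q\ell(e).$$
Triangulate each $R\in\cR$ by joining its center to the vertices and the midpoints on $\partial R$. Let $h$ be affine on each triangle, fix the centers, send $a$ to $a'$ and $m$ to $m'$, and be the identity outside $\Omega$. Up to similarity only finitely many triangles occur. So, if $\varepsilon$ is small, $h-\id$ is $\frac12$--Lipschitz on the plane. Thus $h$ is a biLipschitz homeomorphism that preserves $Q$.

The map $v=u_0\circ h$ has the upper gradient $\frac32\,g_0\circ h$. Its $q$--means over all edges and over all squares of $\cR$ are at most $C\lambda$. Apply Lemma~\ref{lem:collar} to each square, with $C\lambda$ in place of $\lambda$. The resulting maps agree on common edges. Together with the identity on $G$ they form a $C$--Lipschitz map $\tau\colon Q\to Q$. It is monotone, because the fiber over a point of an edge is a union of arcs with a common endpoint, and all other fibers are points. Put $\Phi=\kappa\circ h\circ\tau$ and $w=u\circ\Phi=v\circ\tau$. Then (ii) holds, $w$ is $C\lambda$--Lipschitz on each $\partial R$, and $w=u_0$ on $G$.

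It remains to prove (i). Let $x\in\partial R$, let $a$ be a corner of $R$, and let $\bar a\in G$ be a point nearest to $a$. By \eqref{eq:riesz}, \eqref{eq:good-points}, \eqref{eq:vertex} and H\"older's inequality,
$$d(w(a),w(\bar a))=d(u_0(a'),u_0(\bar a))\leq C\lambda s(R).$$
For every $y\in G$ we have $s(R)\leq|x-y|$, and therefore
$$d(w(x),w(y))\leq C\lambda\big(s(R)+|\bar a-y|\big)\leq C\lambda|x-y|.$$
Now let $x$ and $y$ both lie on edges. If the segment $[x,y]$ meets $G$, apply the last estimate twice. Otherwise the segment meets only finitely many squares of $\cR$, and we use the Lipschitz bound on each of their boundaries. This proves (i).
\end{proof}

Magnifying the holes restores the original normalization in each of them.

\begin{cor}\label{cor:step}
In the situation of Proposition~\ref{prop:holes}, suppose that $\lambda\geq1$ and
\begin{equation}\label{eq:sparse}
(C_1\lambda)^2|\cR|\leq\delta.
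\end{equation}
Then there exist a reparametrization $\Psi$ of $Q$ and a family $\cR'$ of squares of side at most $1/2$ with the following properties:
\begin{enumerate}
\item[(i)] $\Psi$ and $(u\circ\Psi)|_{Q\setminus\cR'}$ are $K$--Lipschitz, where $K$ depends only on $q$ and on an upper bound for $\lambda$.
\item[(ii)] For each $R\in\cR'$, the maps $\Psi|_R$ and $(u\circ\Psi)|_{\partial R}$ are $1$--Lipschitz, and $(u\circ\Psi)|_R$ has an upper gradient with $q$--mean at most $1$.
\end{enumerate}
\end{cor}

\begin{proof}
Precompose $\Phi$ with the map given by Corollary~\ref{cor:magnify} for $A=C_1\lambda$.
\end{proof}

The corollary applies equally on any square $R$ in place of $Q$. To see this, rescale both $R$ and the metric of $X$ by $1/s(R)$, which changes neither Lipschitz constants nor $q$--means.

\section{Proof of the main results}

We begin with a quantitative form of Theorem~\ref{thm:reparam} on the square.

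\begin{prop}\label{prop:square}
For every $q>2$ there exists $K$ with the following property. Let $u\colon Q\to X$ be $1$--Lipschitz on $\partial Q$ and have an upper gradient $g$ with $\|g\|_{L^q}\leq1$. Then there is a reparametrization $\Psi$ of $Q$ such that $\Psi$ and $u\circ\Psi$ are $K$--Lipschitz.
\end{prop}

\begin{proof}
Fix $\lambda\geq2C_1$ so large that $C_1^3\lambda^{2-q}\leq\delta$. By Proposition~\ref{prop:holes}(iii), inequality \eqref{eq:sparse} then holds for every map that satisfies the present hypotheses. Let $K\geq1$ be the constant of Corollary~\ref{cor:step}.

We construct reparametrizations $\Psi_j$ of $Q$ and families $\cR_j$ of squares of side at most $2^{-j}$ that have properties (i) and (ii) of that corollary, always with the same $K$. Start with $\Psi_0=\id$ and $\cR_0=\{Q\}$. Given $\Psi_j$ and $\cR_j$, property (ii) allows us to apply the corollary to $u\circ\Psi_j$ on each $R\in\cR_j$. Let $\Theta_j$ be the reparametrization of $Q$ formed by the resulting maps. Let $\cR_{j+1}$ be the union of the resulting families, and put $\Psi_{j+1}=\Psi_j\circ\Theta_j$.

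Since $\Psi_j$ is $1$--Lipschitz on each $R\in\cR_j$, the map $\Psi_{j+1}$ is $K$--Lipschitz on $R$ and $1$--Lipschitz on each square of $\cR_{j+1}$. On $Q\setminus\cR_j$ it agrees with $\Psi_j$. Lemma~\ref{lem:glue} now gives (i), and the rest of (ii) holds by construction.

We have $|\Psi_{j+1}-\Psi_j|\leq2^{1-j}$. So the maps $\Psi_j$ converge uniformly to a $K$--Lipschitz reparametrization $\Psi$, which agrees with $\Psi_j$ on $Q\setminus\cR_j$. Hence $u\circ\Psi$ is $K$--Lipschitz on the increasing union of the sets $Q\setminus\cR_j$. This union is dense and $u$ is continuous, so $u\circ\Psi$ is $K$--Lipschitz on $Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reparam}]
First precompose $u$ with a reparametrization that collapses a collar onto $\partial M$. We may then assume that $u$ has an upper gradient $g\in L^q$ that is constant near $\partial M$. By dividing each triangle of a smooth triangulation into three quadrilaterals, we identify $M$ with a finite complex of unit squares through a biLipschitz homeomorphism. We multiply $g$ by a constant accordingly. Move the complex by a generic diffeomorphism supported away from $\partial M$. Fubini's theorem then shows that $g^q$ is integrable over every edge.

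Apply Lemma~\ref{lem:collar} to all faces, with one sufficiently large $\lambda$. As in the proof of Proposition~\ref{prop:holes}, the resulting maps form a reparametrization $\tau$ of $M$. On each face, $u\circ\tau$ has Lipschitz boundary values and an upper gradient in $L^q$. After rescaling the metric of $X$, we can apply Proposition~\ref{prop:square} to each face. The maps so obtained are the identity on the edges, so they form a reparametrization $\Psi'$ of $M$. With $\Psi=\tau\circ\Psi'$, the map $u\circ\Psi$ is Lipschitz. Lemma~\ref{lem:area} gives the equality of areas.
\end{proof}

For Theorem~\ref{thm:connected} we need fillings of bounded energy with a prescribed parametrization of the boundary. Such fillings appear in \cite{LWY20}. We include a short derivation from the metric version of Morrey's lemma \cite{FW20}, which reads as follows. If $Y$ is a complete metric space, $U\in W^{1,2}(D,Y)$ and $\varepsilon>0$, then there is a diffeomorphism $\varphi$ of $\overline D$ with
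$$E_+^2(U\circ\varphi)\leq\frac4\pi\Area(U)+\varepsilon.$$

\begin{lem}\label{lem:energy}
For every $C_0$ there exists $A$ with the following property. If $X$ has a $(C_0,4)$--quadratic isoperimetric inequality, then every $1$--Lipschitz map $\partial Q\to X$ extends to a map $Q\to X$ that has an upper gradient $g$ with $\|g\|_{L^2}\leq A$.
\end{lem}

\begin{proof}
Identify $Q$ with $\overline D$ by a fixed biLipschitz homeomorphism. In this proof, bounded means bounded in terms of $C_0$. The given loop $c\colon S^1\to X$ has bounded Lipschitz constant and length at most $4$. So it is the trace of some $u\in W^{1,2}(D,X)$ with $\Area(u)\leq16C_0$. Define $U\in W^{1,2}(D,X\times\R^2)$ by
$$U(re^{i\theta})=\begin{cases}\big(u(2re^{i\theta}),0\big),&r\leq1/2,\\ \big(c(e^{i\theta}),(2r-1)e^{i\theta}\big),&r>1/2.\end{cases}$$
Its area is bounded, so $U\circ\varphi$ has bounded energy for some diffeomorphism $\varphi$. Energy is conformally invariant. We may therefore assume that $\varphi$ preserves orientation and fixes the three cube roots of unity. Write $\varphi(e^{i\theta})=e^{i(\theta+b(\theta))}$, where $b$ is periodic and $|b|\leq2\pi/3$.

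The second component of $U\circ\varphi$ has trace $\varphi|_{S^1}$, so this map is bounded in $W^{1/2,2}$. An arc of length at most $2\pi/3$ is sent by $\varphi$ to an arc of length at most $4\pi/3$, and the length of such an arc is comparable to its chord. It follows that $b$ is bounded in $W^{1/2,2}$ as well. Hence there is a real function $\beta$ on $S^1\times[0,1]$, bounded in $W^{1,2}$, with traces $b$ at $t=0$ and $0$ at $t=1$.

Glue the annulus $(\theta,t)\mapsto c(e^{i(\theta+\beta(\theta,t))})$ to the first component of $U\circ\varphi$. The result is a Sobolev disc of bounded energy with trace $c$. A suitable representative has the required upper gradient.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:connected}]
The radial projection from $\partial Q$ to the unit circle about $c_Q$ is $2$--Lipschitz. So, after scaling, we may assume that $l_0\geq4$ and that we are given a $1$--Lipschitz map $c\colon\partial Q\to X$. We must extend it to $Q$ with a Lipschitz constant that depends only on $C_0$.

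Let $u$ and $g$ be given by Lemma~\ref{lem:energy}. Apply Proposition~\ref{prop:holes} with $q=1$, for every power of two $\lambda\geq C_1(A+1)$, and call the resulting families $\cR(\lambda)$. Summing over these $\lambda$, we obtain
$$\sum_\lambda\lambda^2|\cR(\lambda)|\leq C_1\sum_\lambda\lambda\int_{\{g>\lambda/C_1\}}g\leq2C_1^2\int_Qg^2\leq2C_1^2A^2.$$
So \eqref{eq:sparse} holds for one of the first $\lceil2C_1^4A^2/\delta\rceil$ values of $\lambda$. For this $\lambda$, Corollary~\ref{cor:step} gives a family $\cR_1$ of squares of side at most $1/2$ and a $K$--Lipschitz extension $w_1\colon Q\setminus\cR_1\to X$ of $c$ that is $1$--Lipschitz on $\partial R$ for each $R\in\cR_1$. The constant $K$ depends only on $C_0$.

We repeat this construction in each $R\in\cR_1$, starting from the loop $w_1|_{\partial R}$. This is possible with the same $K$, because rescaling $X$ by $1/s(R)$ preserves $C_0$ and increases $l_0$. By induction we obtain families $\cR_j$ of squares of side at most $2^{-j}$ and maps $w_j\colon Q\setminus\cR_j\to X$, each of which extends the preceding one. By Lemma~\ref{lem:glue} they are all $K$--Lipschitz. The union of their domains is dense and $X$ is complete, so they extend to a $K$--Lipschitz map on $Q$.
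\end{proof}

To deduce Theorem~\ref{thm:PD} we need the higher integrability of area minimizers up to the boundary. The argument is the one used for discs in \cite{LW17} and \cite{LW18}. Recall that a Jordan curve is \emph{chord-arc} if it is biLipschitz homeomorphic to a circle.

\begin{lem}\label{lem:gehring}
Let $X$ have a local quadratic isoperimetric inequality, and let $\Gamma$ consist of disjoint chord-arc curves. Let $u$ minimize area in $\Lambda(M,\Gamma,X)$ and be infinitesimally isotropic, in the sense of \cite{FW21}, for some Riemannian metric on $M$. Then $u\in W^{1,q}(M,X)$ for some $q>2$.
\end{lem}

\begin{proof}
By \cite[Theorem 1.4]{FW21}, the map $u$ is continuous on $M$. We work in a conformal chart onto a disc or half-disc, and constants may depend on $u$. Let $g$ be the minimal weak upper gradient of $u$ in this chart. Infinitesimal isotropy gives
$$\int_Bg^2\leq\frac4\pi\Area(u|_B)$$
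for all measurable sets $B$, see \cite[Section 4]{FW21}.

Let $B$ be a small disc in the interior or a small half-disc centered on the boundary, and let $\partial'B$ be the circular part of $\partial B$. For each center and almost every radius, $u|_{\partial'B}$ has length at most $l=\int_{\partial'B}g$. In the case of a half-disc, $u$ maps the diameter monotonically onto a short subarc of $\Gamma$. This subarc has length at most $Cl$ by the chord-arc condition. So in both cases the loop $u|_{\partial B}$ has length at most $Cl$.

If $l$ is small, there are Sobolev maps on $B$ with the same trace as $u|_B$ and with area at most $Cl^2+\varepsilon$, for any $\varepsilon>0$. This follows from the isoperimetric inequality and \cite[Lemma 4.8]{LW18}, as in \cite[Section 5]{FW21}. Minimality gives $\Area(u|_B)\leq Cl^2$. If $l$ is not small, the same bound holds with a larger constant because $u$ has finite area. Thus
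$$\int_Bg^2\leq C\Big(\int_{\partial'B}g\Big)^2.$$
In a boundary chart, extend $g$ by reflection. Taking square roots and averaging over radii, we obtain
$$\Big(\frac1{r^2}\int_{B(z,r)}g^2\Big)^{1/2}\leq\frac C{r^2}\int_{B(z,8r)}g$$
for all small discs. By Gehring's lemma \cite[Chapter V]{Gia83}, $g$ is locally in $L^q$ for some $q>2$. Finitely many charts cover $M$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:PD}]
We use the following construction from \cite[Section 3.2]{CF23}. Attach to $X$ a flat cylinder along each curve of $\Gamma$. The resulting space $\tilde X$ is proper and has a local quadratic isoperimetric inequality. The free ends of the cylinders form a disjoint union $\tilde\Gamma$ of chord-arc curves, and collapsing the cylinders gives a $1$--Lipschitz retraction $\rho\colon\tilde X\to X$. Let $b_0$ be the total area of the cylinders. For every $M\in\mathcal M(k,p)$ one has
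$$a(M,\tilde\Gamma,\tilde X)=a(M,\Gamma,X)+b_0.$$
Moreover, if $v\in\Lambda(M,\tilde\Gamma,\tilde X)$, then $\rho\circ v\in\Lambda(M,\Gamma,X)$ and $\Area(\rho\circ v)\leq\Area(v)-b_0$. The hypotheses of (i) and (ii) thus pass to $\tilde\Gamma$, and Lipschitz minimizers project to Lipschitz minimizers. So we may assume that the curves of $\Gamma$ are chord-arc.

By \cite[Theorems 1.2 and 1.3]{FW21}, the infimum in (i) or (ii) is attained by an infinitesimally isotropic map $u\in\Lambda(M,\Gamma,X)$. By Lemma~\ref{lem:gehring}, we have $u\in W^{1,q}(M,X)$ for some $q>2$.

Identify a boundary circle of $M$ with $\R/\Z$. The trace of $u$ on it has the form $\gamma(x+b(x))$, where $\gamma$ is a biLipschitz parametrization of a curve of $\Gamma$ and $b$ is continuous and periodic. Regard $\gamma^{-1}$ as a map to $S^1$, and extend it to a Lipschitz map $X\to\R^2$. Composing this map with $u$ shows that $e^{2\pi i(x+b(x))}$ belongs to $W^{1-1/q,q}$. Since $b$ is continuous, it belongs to $W^{1-1/q,q}$ too. Choose a real function $\beta\in W^{1,q}(\R/\Z\times[0,1])$ with traces $b$ at $t=0$ and $0$ at $t=1$, and attach to $u$ the annulus $(x,t)\mapsto\gamma(x+\beta(x,t))$. This annulus takes its values in $\Gamma$ and so has area zero.

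Doing this for each boundary circle, we obtain an area minimizer of class $W^{1,q}$ with Lipschitz trace, on a surface diffeomorphic to $M$. Theorem~\ref{thm:reparam} turns it into a Lipschitz map with the same trace and the same area.
\end{proof}

The proof shows more when the curves of $\Gamma$ are chord-arc. In that case every infinitesimally isotropic minimizer has the same image and the same area as a Lipschitz minimizer, which arises from it by attaching collars of zero area and reparametrizing.

\section{Lipschitz extensions and quadratic Dehn functions}\label{sec:extensions}

We now prove the two corollaries and show that the exponent in Theorem~\ref{thm:reparam} is optimal.

\begin{proof}[Proof of Corollary~\ref{cor:equiv}]
Theorem~\ref{thm:connected} shows that (i) implies (ii). For the converse, let $c$ be a Lipschitz loop. Its constant speed parametrization is $\ell(c)/4$--Lipschitz, so it bounds a Lipschitz disc of area at most $C\ell(c)^2$. The two parametrizations are joined by a Lipschitz annulus that takes its values in the image of $c$ and has area zero. This gives (i).

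A complete length space that satisfies (ii) admits Lipschitz extensions, with a uniform constant, from both $S^0$ and $S^1$. Statement (iii) then follows from the Whitney-type extension theorem in \cite{LS05}, since $\R^2$ has Nagata dimension $2$. Finally, (ii) is a special case of (iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
Let $X$ be the universal cover of a closed Riemannian manifold with fundamental group $G$. By the filling theorem, see \cite{Bri02}, the Dehn function of $G$ and the filling area function of $X$ have the same growth. Short loops have fillings of quadratic area because $X$ has bounded geometry. So $X$ has a quadratic isoperimetric inequality.

By the stability theorem of \cite{LWY20}, the asymptotic cones of a proper geodesic space with a quadratic isoperimetric inequality have such an inequality as well. They are complete, so Theorem~\ref{thm:connected} applies both to $X$ and to its cones. Every finitely presented group $G$ arises from some closed manifold, and each asymptotic cone of $G$ is biLipschitz homeomorphic to one of $X$.
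\end{proof}

Finally, let $f(t)=t^{-1}\sin t$, and define $u\colon\overline D\to\R$ by $u(0)=0$ and
$$u(z)=f\big(\log\log(10/|z|)\big)\qquad\text{for }z\neq0.$$
This function is continuous, constant on $S^1$ and of class $W^{1,2}$. Since $f$ has infinite variation at infinity, $u$ has infinite variation along every path from $S^1$ to the origin. If $\Psi\colon\overline D\to\overline D$ is any continuous surjection, then it maps some segment onto such a path. Therefore $u\circ\Psi$ is not Lipschitz, and Theorem~\ref{thm:reparam} fails for $q=2$.

\end{document}
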